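\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\ob}{\mathrm{ob}}
\newcommand{\id}{\mathrm{id}}
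\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}

\title[Lifting obstructions of locally compact groups]{Lifting obstructions of locally compact groups on operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the realisation problem for the lifting obstruction of $G$-kernels of second countable, locally compact groups: every class in Moore's group $H^3_b(G,\bT)$ arises on the hyperfinite II$_1$ factor $\cR$, and every class arises on the Cuntz algebra $\cO_2$. For von Neumann algebras the centre, and the action on it, may also be prescribed. When $G$ is amenable, we show that the obstruction classifies $G$-kernels on $\cR$ up to tensoring with one fixed action. Finally, we show that realisation fails in degree two: there is a $2$-cocycle on a residually finite group which is the obstruction of no projective representation on $\cR$ or on an exact C$^*$-algebra.
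\end{abstract}
\maketitle

\section*{Introduction}
A $G$-kernel on an operator algebra $B$ is an embedding of a group $G$ into the outer automorphism group of $B$. Kernels were first studied for abstract groups by Eilenberg and MacLane, who attached to them a class in third cohomology and proved that every class occurs \cite{EM47}. They entered operator algebras through the classification of periodic automorphisms \cite{CO77}, and Sutherland developed their theory for second countable, locally compact groups \cite{SU80}. In this generality one asks for a Borel lift to $\Aut(B)$, and the \emph{lifting obstruction} lies in the group $H^3_b(G,Z\cU(B))$ of Moore \cite{MO76} (see Section \ref{subsec:kernels}).

For countable amenable groups, the obstruction is a complete invariant of $G$-kernels on the hyperfinite II$_1$ factor $\cR$, by the work of Connes, Jones and Ocneanu \cite{CO77,JO80,OC85}. Non-discrete groups are of particular interest in physics, where the obstruction is known as the anomaly of a symmetry. For a compact Lie group one has $H^3_b(G,\bT)\cong H^4(BG,\bZ)$ \cite{WI73}. This is the group that contains the levels of loop group representations and the class defining the string group.

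The obstruction of a kernel is the degree three counterpart of the class in $H^2_b(G,Z\cU(B))$ attached to a projective representation $G\to P\cU(B)$. Gir\'on Pacheco recently asked which values the latter class can take, for locally compact $G$ \cite{GP25}. He showed that only the trivial class arises on the Jiang--Su algebra $\cZ$, that some classes of $Sp(2n,\bZ)$ do not arise on $\cR$, and that all classes of countable exact groups arise on $\cO_2$. In degree three there are K-theoretic restrictions too \cite{EGP23,IZ23}. The algebras $\cR$ and $\cO_2$ are the basic amenable algebras for which such restrictions disappear, and this leads to the following question.

\begin{question}\label{ques:main}
Let $G$ be a second countable, locally compact group. Which classes in $H^3_b(G,\bT)$ are lifting obstructions of $G$-kernels on $\cR$, and which on $\cO_2$? What happens in degree two?
\end{question}

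For discrete $G$, Jones realised every class of degree three on $\cR$ \cite{JO79}, and Izumi deduced the same for $\cO_2$ \cite[Theorem 2.4]{IZ23}. Jones passes to an extension of $G$ on which the cocycle becomes trivial, and forms a twisted crossed product by the kernel of this extension. For non-discrete $G$ the corresponding kernel is not locally compact, so this crossed product is not available. Progress has been made only recently, and for compact groups. Nishihara solved the realisation problem for compact groups on full factors, obtaining a model of the string group \cite{NI26}. Bischoff and Karmakar used conformal nets to realise all classes of tori on the hyperfinite III$_1$ factor, and to construct anomalous kernels of compact simple Lie groups (see \cite{BK26} and the companion paper discussed there). We answer the first part of Question \ref{ques:main} for all groups.

\begin{theorem*}[{cf.\ Theorem \ref{thm:R} and Theorem \ref{thm:O2}}]
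Let $G$ be a second countable, locally compact group. Every class in $H^3_b(G,\bT)$ is the lifting obstruction of a $G$-kernel on $\cR$, and of a $G$-kernel on $\cO_2$.
\end{theorem*}

No amenability, unimodularity or Lie structure is assumed. It follows that every class arises on every McDuff factor, and so on every injective factor that is not of type I. We prove the von Neumann algebraic statement with an arbitrary centre: given a continuous action of $G$ on an abelian von Neumann algebra $A$, every class in $H^3_b(G,\cU(A))$ arises on $A\vt\cR$. This is the full analogue of the theorem of Eilenberg and MacLane.

For $\cR$, we perform a version of Jones' construction not on $G$, but on the countable set of points of a Poisson process in $G\times\bZ$. This produces an algebra with a large centre. However, the cocycle does not see the $\bZ$-coordinate. Translation in that coordinate therefore commutes with the whole construction, and the crossed product by $\bZ$ is a factor which is still injective. For $\cO_2$ one needs norm continuity, which a Borel cocycle does not provide. We obtain it by inducing a C$^*$-algebra and a correspondence to a Polish group extension of $G$. We then pass to a Toeplitz--Pimsner algebra, following the strategy of Kumjian \cite{KU04} and of Kitamura \cite{KI24}, who used it for actions of countable tensor categories.

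The Poisson process also gives a uniqueness statement.

\begin{theorem*}[{cf.\ Theorem \ref{thm:stable}}]
Let $G$ be amenable. There is a continuous action $\sigma$ of $G$ on $\cR$ such that two $G$-kernels $\alpha,\alpha'$ on $\cR$ have the same lifting obstruction if and only if $\alpha\otimes\sigma$ and $\alpha'\otimes\sigma$ are conjugate.
\end{theorem*}

Hence $H^3_b(G,\bT)$ is exactly the set of $G$-kernels on $\cR$ up to this stable form of conjugacy. We do not determine which kernels absorb $\sigma$.

In the final section we show by an elementary argument that degree two behaves differently. There is a class of order two on a finitely generated, residually finite group which arises neither on $\cR$ nor on any exact C$^*$-algebra. In particular, exactness of the group cannot be dropped from the result of \cite{GP25} on $\cO_2$.

\section{Preliminaries}
Throughout, $G$ is a second countable, locally compact Hausdorff group with identity $e$, and von Neumann algebras have separable predual. In this section $B$ is either a von Neumann algebra or a simple separable C$^*$-algebra. In the first case $\cU(B)$ carries the $\sigma$-strong topology and $\Aut(B)$ the $u$-topology. In the second, $\cU(B)$ is the unitary group of the multiplier algebra with the strict topology (the norm topology, if $B$ is unital), and $\Aut(B)$ carries the point-norm topology. All these groups are Polish. We write $\bK$ for the compact operators.

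A Borel homomorphism between Polish groups is continuous, and the quotient of a Polish group by a closed subgroup has a Borel section \cite[Propositions 4 and 5]{MO76}. An injective Borel map between standard Borel spaces has Borel image and Borel inverse \cite[Corollary 15.2]{KE95}. In particular, for a von Neumann algebra, a map into $\cU(B)$ or $\Aut(B)$ is Borel as soon as its matrix coefficients are. Applying the last two facts to the quotient by a stabiliser gives the following.

\begin{lemma}\label{lem:selection}
Let a Polish group $H$ act continuously on a Polish space, and let $x$ be a point. There is a Borel map $w\colon Hx\to H$ with $w(y)y=x$ for all $y\in Hx$.
\end{lemma}

For a Polish $G$-module $N$, we write $Z^n_b(G,N)$ for the group of Borel maps $G^n\to N$ which satisfy the cocycle identity everywhere, and $H^n_b(G,N)$ for the resulting cohomology \cite{MO76}.

\subsection{$G$-kernels}\label{subsec:kernels}
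\begin{definition}
An \emph{$\omega$-anomalous action} of $G$ on $B$ is a pair of Borel maps $\alpha\colon G\to\Aut(B)$ and $u\colon G\times G\to\cU(B)$ such that, for all $g,h,k\in G$,
\begin{align}
\alpha_g\alpha_h&=\Ad u(g,h)\circ\alpha_{gh},\label{eqn:anom1}\\
\alpha_g(u(h,k))\,u(g,hk)&=\omega(g,h,k)\,u(g,h)\,u(gh,k),\label{eqn:anom2}
\end{align}
where $\omega$ takes values in $Z\cU(B)$. A \emph{$G$-kernel} is an injective homomorphism $G\to\Out(B)$ which has a Borel lift to $\Aut(B)$.
\end{definition}

Any Borel lift $\alpha$ of a $G$-kernel is part of an $\omega$-anomalous action. It restricts to a continuous action on the centre, and $\omega\in Z^3_b(G,Z\cU(B))$. The class $\ob(\alpha)=[\omega]$ depends only on the kernel \cite{SU80}. Two kernels are \emph{conjugate} if some isomorphism of the underlying algebras carries one to the other.

\begin{lemma}\label{lem:reduce}
Let $(\alpha,u)$ be an $\omega$-anomalous action on $B$.
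\begin{enumerate}[label=(\roman*)]
\item Let $p\in B$ be a non-zero projection, of central support $1$ in the von Neumann case. If every $\alpha_g(p)$ is unitarily equivalent to $p$, then $pBp$ has an $\omega$-anomalous action which induces the same action on the centre.
\item Let $B$ be unital. There is a $G$-kernel with obstruction $[\omega]$, inducing the same action on the centre, on $B\vt\cR$ in the von Neumann case and on $B\otimes\cO_\infty$ in the C$^*$-case.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By Lemma \ref{lem:selection} there is a Borel map $w\colon G\to\cU(B)$ such that $w_g\alpha_g(p)w_g^*=p$. The pair
\[
\alpha'_g=\Ad w_g\circ\alpha_g,\qquad u'(g,h)=w_g\alpha_g(w_h)u(g,h)w_{gh}^*
\]
satisfies \eqref{eqn:anom1} and \eqref{eqn:anom2} with the same $\omega$. As each $\alpha'_g$ fixes $p$, each $u'(g,h)$ commutes with $p$, so the pair restricts to $pBp$. In the C$^*$-case $pu'$ is Borel for the norm topology, because multiplication by $p$ is continuous from the strict topology to the norm topology.

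(ii) Let $D$ be $\cR$ or $\cO_\infty$, and suppose that $\rho$ is a continuous action on $D$ with $\rho_g$ outer for all $g\neq e$. Then $(\alpha\otimes\rho,u\otimes1)$ is $\omega$-anomalous. If $\alpha_g\otimes\rho_g=\Ad v$, then some slice $y\in D$ of $v$ is non-zero and satisfies $yx=\rho_g(x)y$ for all $x\in D$. As $D$ has trivial centre, $y$ is a multiple of a unitary, and so $g=e$.

For $D=\cR$ such an action was constructed by Blattner \cite{BL58}. For $D=\cO_\infty$ we use the quasi-free action. Represent $\cO_\infty$ irreducibly by the creation operators on the full Fock space of $L^2(G)\otimes\ell^2(\bN)$, with vacuum $\xi_0$. Let $\rho_g=\Ad F_g$, where $F_g$ is the second quantisation of $\lambda_g\otimes1$. For a unit vector $\xi\in L^2(G)$, one checks on monomials that
\[
\lim_{j\to\infty}\langle x(\xi\otimes\delta_j),\xi\otimes\delta_j\rangle=\langle x\xi_0,\xi_0\rangle\qquad(x\in\cO_\infty).
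\]
If $\rho_g$ is inner then $F_g\in\cO_\infty$. Thus $\langle\lambda_g\xi,\xi\rangle=1$ for all such $\xi$, and $g=e$.
\end{proof}

\subsection{Two cochains}
Let $\theta$ be a continuous action of $G$ on an abelian von Neumann algebra $A$. The case $A=\mathbb{C}$ is the one needed for factors. For Borel maps $F\colon G^n\to\cU(A)$ and $f\colon G\to\cU(A)$ put
\[
(g\cdot F)(x_1,\dots,x_n)=\theta_g\big(F(g^{-1}x_1,\dots,g^{-1}x_n)\big),\qquad \partial f(x,y)=f(x)f(y)^*.
\]
The next lemma is the usual descent of a cocycle along the bar resolution.

\begin{lemma}\label{lem:cochains}
Let $\omega\in Z^3_b(G,\cU(A))$. There are Borel maps $(g,x,y)\mapsto\varphi_g(x,y)$ and $(g,h,x)\mapsto f_{g,h}(x)$ from $G^3$ to $\cU(A)$ such that
\begin{align}
\varphi_g\,(g\cdot\varphi_h)&=(\partial f_{g,h})\,\varphi_{gh},\label{eqn:phi}\\
(g\cdot f_{h,k})\,f_{g,hk}&=\omega(g,h,k)\,f_{g,h}\,f_{gh,k}.\label{eqn:f}
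\end{align}
\end{lemma}
\begin{proof}
Let $W(g_0,g_1,g_2,g_3)=\theta_{g_0}(\omega(g_0^{-1}g_1,g_1^{-1}g_2,g_2^{-1}g_3))$. Then $g\cdot W=W$, and the cocycle identity reads
\[
\prod_{j=0}^4W(g_0,\dots,\widehat{g_j},\dots,g_4)^{(-1)^j}=1.
\]
Set $\varphi_g(x,y)=W(e,g,x,y)$ and $f_{g,h}(x)=W(e,g,gh,x)^*$. The identity at $(e,g,gh,x,y)$ is \eqref{eqn:phi}, and the identity at $(e,g,gh,ghk,x)$ is \eqref{eqn:f}.
\end{proof}

\section{$G$-kernels on the hyperfinite II$_1$ factor}\label{sec:R}
By Lemma \ref{lem:cochains}, we need an injective factor on which all functions of two variables act, in such a way that $\partial f$ acts as conjugation by $f$. We first do this for functions on a countable set. This step is a reformulation of the construction in \cite{JO79}.

Fix a countably infinite set $I$. The Polish group $\Sym(I)$ acts on functions on $I$ and on $I\times I$, and we again write $\partial f(i,j)=f(i)f(j)^*$.

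\begin{lemma}\label{lem:Q}
There are an injective II$_\infty$ factor $Q$, a unital inclusion $\ell^\infty(I)\subset Q$, and continuous trace preserving actions $b$ of $\bT^{I\times I}$ and $t$ of $\Sym(I)$ on $Q$, such that
\begin{equation}\label{eqn:Q}
t_sb_ct_s^{-1}=b_{s\cdot c},\qquad t_s(f)=s\cdot f,\qquad b_c(f)=f,\qquad b_{\partial f}=\Ad f
\end{equation}
for all $s\in\Sym(I)$, $c\in\bT^{I\times I}$ and $f\in\bT^I$.
\end{lemma}
\begin{proof}
Let $P\cong\cR$ be the tracial infinite tensor product of copies of $M_2$, indexed by the sites $(i,j,m)\in I\times I\times\bN$. On $P\vt B(\ell^2(I))$, let $b_c$ act by $\Ad\operatorname{diag}(c(i,j),1)$ at each site $(i,j,m)$ and trivially on $B(\ell^2(I))$. Let $t_s$ send the site $(i,j,m)$ to $(si,sj,m)$, and act on $B(\ell^2(I))$ through the permutation unitary of $s$. These actions are continuous, preserve $\tau\otimes\Tr$, and satisfy the first three identities in \eqref{eqn:Q}. Put
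\[
Q=\{x\in P\vt B(\ell^2(I)): b_{\partial f}(x)=fxf^*\text{ for all }f\in\bT^I\}.
\]
This is the fixed point algebra of the action $f\mapsto\Ad f^*\circ b_{\partial f}$ of the compact group $\bT^I$, so it is injective. It is invariant under $b$ and $t$, it contains $\ell^\infty(I)$, and the last identity in \eqref{eqn:Q} holds on it.

The algebra $Q$ also contains the fixed point algebra $P_0$ of $b$ in $P$. The unitary flip of two sites $(i,j,m)$ and $(i,j,m')$ lies in $P_0$. Products of such flips move any finite set of sites off itself, so $P_0'\cap P=\mathbb{C}$. Hence the centre of $Q$ is contained in $\ell^\infty(I)$. If $a_{ij}\in P$ is the matrix unit $e_{12}$ at the site $(i,j,1)$, then $a_{ij}\otimes e_{ij}\in Q$. A function on $I$ commuting with all these elements is constant, so $Q$ is a factor. Finally, the infinitely many projections $1\otimes e_{ii}\in Q$ have trace one and sum to $1$, and $(1\otimes e_{ii})Q(1\otimes e_{ii})$ contains a copy of the infinite dimensional algebra $P_0$. Thus $Q$ is of type II$_\infty$.
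\end{proof}

We transfer this structure from $I$ to $G$ by means of a point process. Let $L=G\times\bZ$, and let $n=(e,1)$ generate the second factor. The group $L$ acts by left translation on $L\times[0,1]$, preserving the product of left Haar measure and Lebesgue measure. Let $\Omega$ be the standard Borel space of infinite, locally finite subsets $\Pi\subset L\times[0,1]$. Let $\mu$ be the law of the Poisson process with this intensity (see \cite{LP18}). Then $L$ acts on $(\Omega,\mu)$ in a Borel and measure preserving way. The restrictions of $\Pi$ to the sets $G\times\{m\}\times[0,1]$ are independent and identically distributed. So $n$ acts as a non-trivial Bernoulli shift, and \emph{the action of $\bZ$ is essentially free and ergodic}.

By the Lusin--Novikov theorem \cite[Theorem 18.10]{KE95}, there are Borel maps $p_i\colon\Omega\to L\times[0,1]$ such that $i\mapsto p_i(\Pi)$ is a bijection $I\to\Pi$ for every $\Pi$. The formula
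\[
p_{s(l,\Pi)i}(l\Pi)=l\,p_i(\Pi)
\]
defines a Borel cocycle $s\colon L\times\Omega\to\Sym(I)$. If $x_i(\Pi)$ denotes the $G$-coordinate of $p_i(\Pi)$, then
\begin{equation}\label{eqn:x}
x_{s(l,\Pi)i}(l\Pi)=g\,x_i(\Pi)\qquad\text{for } l=(g,m)\in L.
\end{equation}

\begin{proposition}\label{prop:M}
Let $\theta$ be a continuous action of $G$ on an abelian von Neumann algebra $A$. There are an injective II$_\infty$ factor $(M,\Tr)$, a continuous action $\gamma$ of $G$ on $A\vt M$, and group homomorphisms
\[
f\mapsto\iota(f)\in\cU(A\vt M),\qquad\varphi\mapsto\beta_\varphi\in\Aut(A\vt M),
\]
defined for all Borel maps $f\colon G\to\cU(A)$ and $\varphi\colon G\times G\to\cU(A)$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\gamma_g\beta_\varphi\gamma_g^{-1}=\beta_{g\cdot\varphi}$, $\ \gamma_g(\iota(f))=\iota(g\cdot f)$, $\ \beta_\varphi(\iota(f))=\iota(f)$ and $\beta_{\partial f}=\Ad\iota(f)$.
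\item If $f$ is constant with value $a$, then $\iota(f)=a\otimes1$.
\item The centre-valued trace $T=\id\otimes\Tr$ satisfies $T\beta_\varphi=T$ and $T\gamma_g=\theta_gT$.
\item If $f$ or $\varphi$ depends on a parameter in a jointly Borel way, then $\iota(f)$ or $\beta_\varphi$ is a Borel function of this parameter.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $A=L^\infty(Z)$. The group $\cU(A)^{I\times I}$ consists of the classes of measurable maps $Z\to\bT^{I\times I}$. It acts pointwise, and continuously, on $A\vt Q=L^\infty(Z,Q)$; we still call this action $b$. Similarly $\cU(A)^I\subset\cU(A\vt Q)$. The identities \eqref{eqn:Q} hold for $c\in\cU(A)^{I\times I}$ and $f\in\cU(A)^I$, and conjugation by $\theta_g\otimes\id$ sends $b_c$ to $b_{\theta_g(c)}$.

For $\Pi\in\Omega$, define $f[\Pi]\in\cU(A)^I$ and $\varphi[\Pi]\in\cU(A)^{I\times I}$ by
\[
f[\Pi](i)=f(x_i(\Pi)),\qquad\varphi[\Pi](i,j)=\varphi(x_i(\Pi),x_j(\Pi)).
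\]
Clearly $(\partial f)[\Pi]=\partial(f[\Pi])$. By \eqref{eqn:x}, for $l=(g,m)$ we have
\begin{equation}\label{eqn:equiv}
(g\cdot f)[l\Pi]=\theta_g\big(s(l,\Pi)\cdot f[\Pi]\big),\qquad (g\cdot\varphi)[l\Pi]=\theta_g\big(s(l,\Pi)\cdot\varphi[\Pi]\big).
\end{equation}
Let $N=L^\infty(\Omega,Q)$ with the trace $\int\Tr\,d\mu$. On $A\vt N=L^\infty(\Omega,A\vt Q)$ define
\[
(\gamma_la)(l\Pi)=(\theta_g\otimes t_{s(l,\Pi)})(a(\Pi)),\qquad(\beta_\varphi a)(\Pi)=b_{\varphi[\Pi]}(a(\Pi)),\qquad\iota(f)(\Pi)=f[\Pi].
\]
As $s$ is a cocycle, $\gamma$ is an action of $L$. By Fubini's theorem the matrix coefficients of $\gamma_l$, $\beta_\varphi$ and $\iota(f)$ are Borel in $l$ and in any parameters. In particular $\gamma$ is continuous. From \eqref{eqn:Q} and \eqref{eqn:equiv} we get
\[
\gamma_l\beta_\varphi\gamma_l^{-1}=\beta_{g\cdot\varphi},\qquad\gamma_l(\iota(f))=\iota(g\cdot f),\qquad\beta_\varphi(\iota(f))=\iota(f),\qquad\beta_{\partial f}=\Ad\iota(f).
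\]
So (i)--(iv) hold with $N$ in place of $M$, where $G$ is identified with $G\times\{0\}$.

Now take $l=n$, whose $G$-coordinate is trivial. We see that $\gamma_n$ commutes with every $\beta_\varphi$ and fixes every $\iota(f)$. It also commutes with every $\gamma_g$, and it is the tensor product of $\id_A$ with a trace preserving automorphism of $N$. Put $M=N\rtimes\bZ$, with canonical unitary $U$ and the dual trace. The automorphisms $\gamma_g$ and $\beta_\varphi$ extend to $A\vt M$ by fixing $U$. Since $\iota(f)$ commutes with $U$, the identity $\beta_{\partial f}=\Ad\iota(f)$ continues to hold. The other assertions in (i)--(iv) pass to the extensions directly.

The algebra $M$ is injective, being a crossed product of an injective algebra by $\bZ$. It is a factor because $\bZ$ acts freely and ergodically on the centre $L^\infty(\Omega)$ of $N$. Its trace restricts to the trace of the II$_\infty$ factor $Q$ of constant functions, so $M$ is of type II$_\infty$.
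\end{proof}

\begin{theorem}\label{thm:R}
Let $G$ be a second countable, locally compact group, let $\theta$ be a continuous action of $G$ on an abelian von Neumann algebra $A$, and let $[\omega]\in H^3_b(G,\cU(A))$. There is a $G$-kernel on $A\vt\cR$ which induces $\theta$ on the centre and has lifting obstruction $[\omega]$. In particular, every class in $H^3_b(G,\bT)$ arises on $\cR$.
\end{theorem}
\begin{proof}
With the notation of Lemma \ref{lem:cochains} and Proposition \ref{prop:M}, put
\[
\alpha_g=\beta_{\varphi_g}\gamma_g,\qquad u(g,h)=\iota(f_{g,h}).
\]
These maps are Borel by (iv). By (i) and \eqref{eqn:phi},
\[
\alpha_g\alpha_h=\beta_{\varphi_g(g\cdot\varphi_h)}\gamma_{gh}=\beta_{\partial f_{g,h}}\beta_{\varphi_{gh}}\gamma_{gh}=\Ad u(g,h)\circ\alpha_{gh}.
\]
By (i), (ii) and \eqref{eqn:f}, the automorphism $\alpha_g$ restricts to $\theta_g$ on $A$, and
\[
\alpha_g(u(h,k))\,u(g,hk)=\iota\big((g\cdot f_{h,k})f_{g,hk}\big)=\omega(g,h,k)\,u(g,h)\,u(gh,k).
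\]
So $(\alpha,u)$ is an $\omega$-anomalous action on $A\vt M$.

Let $p\in M$ be a projection of trace one. By (iii), $\alpha_g(1\otimes p)$ has centre-valued trace $1$. It is therefore equivalent to the finite projection $1\otimes p$, and hence unitarily equivalent to it. Lemma \ref{lem:reduce} gives the required kernel on $A\vt pMp\vt\cR$, and $pMp\vt\cR\cong\cR$ by Connes' theorem \cite{CO76}.
\end{proof}

Tensoring with the identity automorphism gives the following consequence.

\begin{corollary}
Every class in $H^3_b(G,\bT)$ is the lifting obstruction of a $G$-kernel on any given McDuff factor, and in particular on any injective factor that is not of type I.
\end{corollary}

We now turn to uniqueness. The group $G$ acts on $\cR_0=L^\infty(\Omega)\rtimes\bZ\cong\cR$ by translating $\Omega$ and fixing the canonical unitary $U$. Denote this action by $\sigma^0$, and let $\sigma=\sigma^0\otimes\id_\cR$.

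We use the following case of the cohomology lemma for hyperfinite equivalence relations \cite[Theorem 5.5]{SU85}. Let $S$ generate a free non-singular action of $\bZ$ on a standard measure space $Y$, let $H_0$ be a dense, normal, Borel subgroup of a Polish group $H$, and let $c\colon Y\to H$ be Borel. Then there is a Borel map $\vartheta\colon Y\to H$ with $\vartheta_{Sy}\,c(y)\,\vartheta_y^{-1}\in H_0$ for almost every $y$.

\begin{lemma}\label{lem:absorb}
Let $G$ be amenable and let $\kappa\colon G\to\Out(\cR)$ be a homomorphism with a Borel lift and trivial lifting obstruction. Then $\sigma^0\otimes\kappa$ and $\sigma$ are conjugate as homomorphisms into $\Out(\cR_0\vt\cR)$.
\end{lemma}
\begin{proof}
Choose a lift $(\kappa,u)$ with $\omega=1$, $\kappa_e=\id$ and $u(g,e)=u(e,g)=1$. We pull it back to $L$ along the projection $L\to G$. Almost surely the points of $\Pi$ have distinct coordinates in $[0,1]$. We replace $\Omega$ by this invariant conull set, on which $L$ acts freely. Let $E$ be the orbit equivalence relation. For $(\Pi',\Pi)\in E$, let $l(\Pi',\Pi)$ be the element of $L$ taking $\Pi$ to $\Pi'$, and write
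\[
\kappa_{\Pi',\Pi}=\kappa_{l(\Pi',\Pi)},\qquad u(\Pi'',\Pi',\Pi)=u\big(l(\Pi'',\Pi'),l(\Pi',\Pi)\big).
\]

We first find Borel maps $\vartheta\colon\Omega\to\Aut(\cR)$ and $w\colon E\to\cU(\cR)$ such that, on an invariant conull set,
\begin{equation}\label{eqn:trivial}
\begin{split}
\vartheta_{\Pi'}\kappa_{\Pi',\Pi}\vartheta_\Pi^{-1}&=\Ad w(\Pi',\Pi),\\
\vartheta_{\Pi''}(u(\Pi'',\Pi',\Pi))&=w(\Pi'',\Pi')\,w(\Pi',\Pi)\,w(\Pi'',\Pi)^*.
\end{split}
\end{equation}
Let $Y$ be the set of those $\Pi$ which contain a point whose $L$-coordinate is the identity. It meets every orbit in a countably infinite set. Translating $p_i(\Pi)$ to such a point gives Borel maps $r_i\colon\Omega\to Y$. Equip $Y$ with a strictly positive convex combination of the measures $(r_i)_*\mu$. A Borel subset of $Y$ is then null exactly when its $L$-saturation is $\mu$-null. Thus $E|_Y$ is a non-singular countable equivalence relation, and it is amenable because it is a cross section of an action of the amenable group $L$. By \cite{CFW81}, after discarding an invariant null set, $E|_Y$ is generated by a free Borel action of $\bZ$, with generator $S$ say.

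The inner automorphisms are dense in $\Aut(\cR)$. So the cohomology lemma gives $\vartheta$ on $Y$ such that $\vartheta_{Sy}\kappa_{Sy,y}\vartheta_y^{-1}$ is inner, after discarding another invariant null set. Fix $r=r_i$ for some $i$, and put $\vartheta_\Pi=\vartheta_{r(\Pi)}\kappa_{\Pi,r(\Pi)}^{-1}$ for $\Pi\notin Y$. The pairs $(Sy,y)$ for $y\in Y$ and $(\Pi,r(\Pi))$ for $\Pi\notin Y$ are the edges of a tree on each $E$-class. On each of these edges, $\kappa'_{\Pi',\Pi}=\vartheta_{\Pi'}\kappa_{\Pi',\Pi}\vartheta_\Pi^{-1}$ is inner.

By \eqref{eqn:anom2} with $\omega=1$, the set $\cU(\cR)\times E$ is a groupoid with product
\[
(v,\Pi'',\Pi')(v',\Pi',\Pi)=\big(v\,\kappa'_{\Pi'',\Pi'}(v')\,\vartheta_{\Pi''}(u(\Pi'',\Pi',\Pi)),\Pi'',\Pi\big),
\]
and $(v,\Pi',\Pi)\mapsto\Ad v\circ\kappa'_{\Pi',\Pi}$ is a homomorphism to $\Aut(\cR)$. Lift the edges to the kernel of this homomorphism in a Borel way, and multiply the lifts along paths in the tree. This gives a Borel homomorphism $(\Pi',\Pi)\mapsto(w(\Pi',\Pi)^*,\Pi',\Pi)$ from $E$ into that kernel, which is precisely \eqref{eqn:trivial}.

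Let $P=L^\infty(\Omega,\cR)$. Let $a_l$ and $a^0_l$ be the tensor products of the translation by $l$ with $\kappa_l$ and with $\id$ respectively, so that $a_n=a^0_n$. Define $\Theta\in\Aut(P)$ by $\Theta(x)(\Pi)=\vartheta_\Pi(x(\Pi))$, and $w_l\in\cU(P)$ by $w_l(\Pi)=w(\Pi,l^{-1}\Pi)$. Then \eqref{eqn:trivial} gives
\[
\Theta a_l\Theta^{-1}=\Ad w_l\circ a^0_l,\qquad w_l\,a^0_l(w_{l'})=\Theta(u(l,l'))\,w_{ll'}.
\]
By the first identity, $\Theta$ extends to an automorphism of $P\rtimes\bZ=\cR_0\vt\cR$ with $\Theta(U)=w_nU$. As $u(g,n)=u(n,g)=1$ for $g\in G$, the second gives $w_ga^0_g(w_n)=w_na^0_n(w_g)$. Hence $\Ad w_g\circ\sigma_g$ fixes $w_nU$. So does $\Theta(\sigma^0_g\otimes\kappa_g)\Theta^{-1}$, and these two automorphisms agree on $P$. They are therefore equal.
\end{proof}

\begin{theorem}\label{thm:stable}
Let $G$ be amenable and let $\alpha,\alpha'$ be $G$-kernels on $\cR$. Then $\alpha\otimes\sigma$ and $\alpha'\otimes\sigma$ are conjugate if and only if $\ob(\alpha)=\ob(\alpha')$.
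\end{theorem}
\begin{proof}
The obstruction is a conjugacy invariant and is additive under tensor products, so the condition is necessary. For the converse we use the familiar cancellation argument of \cite{CO77}. Let $\overline{\alpha}$ be the kernel defined by $\alpha$ on the conjugate algebra, so that $\ob(\overline\alpha)=-\ob(\alpha)$. Both $\overline\alpha\otimes\alpha'$ and $\overline\alpha\otimes\alpha$ have trivial obstruction. By Lemma \ref{lem:absorb} we have conjugacies
\[
\alpha\otimes\sigma\cong\alpha\otimes(\overline\alpha\otimes\alpha')\otimes\sigma^0\cong\alpha'\otimes(\overline\alpha\otimes\alpha)\otimes\sigma^0\cong\alpha'\otimes\sigma.\qedhere
\]
\end{proof}

\section{$G$-kernels on the Cuntz algebra $\cO_2$}\label{sec:O2}
The construction above does not adapt directly to C$^*$-algebras, as the Borel functions $\varphi_g$ need not lie in a norm separable algebra. Instead we encode the cocycle in a Polish group.

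Fix $\omega\in Z^3_b(G,\bT)$. Let $\widetilde K=\cU(L^\infty(G))$ and $K=\widetilde K/\bT$, which are Polish $G$-modules under left translation. We write $[f]\in K$ for the class of $f\in\widetilde K$. By \eqref{eqn:f}, the map $(g,h)\mapsto[f_{g,h}]$ belongs to $Z^2_b(G,K)$. By \cite[Theorem 10]{MO76}, every such cocycle comes from a topological group extension. So there are a short exact sequence of Polish groups
\[
1\to K\to\Gamma\to G\to1
\]
and a Borel section $g\mapsto\hat g$ such that
\begin{equation}\label{eqn:section}
\hat g\,\hat h=[f_{g,h}]\,\widehat{gh},\qquad \eta[f]\eta^{-1}=[\eta\cdot f]\qquad(\eta\in\Gamma,\ f\in\widetilde K).
\end{equation}
Here $\Gamma$ acts on $\widetilde K$ through $G$. Since $\Gamma\to G$ is open, a continuous, right $K$-invariant function on $\Gamma$ is a continuous function on $G$. The same holds for functions that depend on a further parameter.

Let $Y$ be a separable Banach space with a strongly continuous isometric action of $K$. Call a map $\xi\colon\Gamma\to Y$ \emph{equivariant} if $\xi(\eta k)=k^{-1}\cdot\xi(\eta)$ for all $\eta\in\Gamma$ and $k\in K$. Let $\Ind(Y)$ be the Banach space of continuous equivariant maps $\xi$ for which $\eta K\mapsto\|\xi(\eta)\|$ lies in $C_0(G)$, with the supremum norm. The group $\Gamma$ acts on $\Ind(Y)$ by left translation. As $K$ has no Haar measure in general, it is not evident that this space is non-zero. We adapt the argument of Douady and dal Soglio-H\'erault for Banach bundles (see \cite[Appendix C]{FD88}).

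\begin{lemma}\label{lem:ind}
For each $\eta\in\Gamma$, evaluation at $\eta$ has dense image in $Y$. The space $\Ind(Y)$ is separable, and the action of $\Gamma$ on it is strongly continuous.
\end{lemma}
\begin{proof}
Say that a map is \emph{$\varepsilon$-continuous} if every point has a neighbourhood whose image has diameter less than $\varepsilon$. Given $\eta\in\Gamma$, $y\in Y$ and $\delta>0$, every sufficiently small open $V\ni\eta$ satisfies $\|k\cdot y-y\|<\delta$ for all $k\in K\cap V^{-1}V$. Choose representatives $v\in V$ for the cosets in $VK/K$, and put $\zeta(vk)=k^{-1}\cdot y$. Then $\zeta$ is an equivariant map on $VK$ of constant norm, and $\|\zeta-y\|<\delta$ on $V$. In particular $\zeta$ is $3\delta$-continuous.

Suppose that $\xi$ is equivariant and $\varepsilon$-continuous on $\Gamma$. At each $\eta$, apply the above with $y=\xi(\eta)$, and with $V$ so small that $\|\xi-y\|<\varepsilon$ on $V$. By equivariance, $\|\zeta-\xi\|<\varepsilon+\delta$ on $VK$. Patch these maps together with a locally finite partition of unity on $G$, subordinate to the sets $VK/K$. The result is an equivariant, $3\delta$-continuous map $\xi'$ with $\|\xi'-\xi\|_\infty\leq\varepsilon+\delta$.

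Now start with $\xi_0=\psi\zeta$, where $\zeta$ is as in the first paragraph and $\psi\in C_c(VK/K,[0,1])$ equals $1$ at $\eta K$. Repeating the last step with $\delta/2,\delta/4,\dots$ gives a uniformly convergent sequence. Its limit $\xi$ is continuous and equivariant, and $\|\xi-\xi_0\|_\infty\leq7\delta$. So $\psi\xi\in\Ind(Y)$, and its value at $\eta$ is within $8\delta$ of $y$. This proves the first claim.

The space $\Gamma\times Y$ is Lindel\"of. So by the first claim, there is a sequence $(\xi_j)$ in $\Ind(Y)$ such that $\{\xi_j(\eta)\}_j$ is dense in $Y$ for every $\eta$. A partition of unity shows that $\sum_jC_0(G)\xi_j$ is dense in $\Ind(Y)$, which gives separability. Finally, let $\xi\in\Ind(Y)$ have compact support in $G$. The function $(\eta',\eta K)\mapsto\|\xi(\eta'^{-1}\eta)-\xi(\eta)\|$ is continuous on $\Gamma\times G$ and vanishes when $\eta'$ is the identity. For $\eta'$ near the identity it is supported in a fixed compact subset of $G$. It therefore tends to zero uniformly on $G$, and strong continuity follows.
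\end{proof}

We want the following structure on a separable C$^*$-algebra $B$, which we call a \emph{$(\Gamma,\widetilde K)$-action}. It consists of a continuous action $\gamma$ of $\Gamma$ on $B$, and a strictly continuous homomorphism $v$ from $\widetilde K$ to the unitary multipliers of $B$, such that
\begin{equation}\label{eqn:crossed}
v(z)=z1,\qquad\gamma_{[f]}=\Ad v(f),\qquad\gamma_\eta(v(f))=v(\eta\cdot f)
\end{equation}
for all $z\in\bT$, $f\in\widetilde K$ and $\eta\in\Gamma$.

Let $D=\bK(L^2(G))$. The group $\widetilde K$ acts on $L^2(G)$ by multiplication, so $K$ acts on $D$ by $[f]\cdot d=fdf^*$. Put $C=\Ind(D)$, a separable C$^*$-algebra under pointwise operations.

\begin{lemma}\label{lem:C}
The algebra $C$ is nuclear and has a $(\Gamma,\widetilde K)$-action. Every proper ideal of $C$ is contained in the kernel of some evaluation.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:ind}, $C$ is a $C_0(G)$-algebra whose fibre maps are the evaluations $C\to D$. Every irreducible representation factors through a fibre. This gives the last assertion, and shows that $C$ is of type I and hence nuclear.

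Let $\gamma$ be left translation, and define the multiplier $v(f)$ by
\[
v(f)(\eta)=\eta^{-1}\cdot f\in\cU(L^2(G)).
\]
This function is strictly continuous and right $K$-invariant, and its values commute with $\widetilde K$. So it does multiply $C$ into itself. For $a\in C$, the function $(f,\eta K)\mapsto\|(\eta^{-1}\cdot f-1)a(\eta)\|$ is continuous on $\widetilde K\times G$, vanishes at $f=1$, and is bounded by $2\|a(\eta)\|$. Hence $v$ is strictly continuous. By \eqref{eqn:section} we have $[f]^{-1}\eta=\eta[\eta^{-1}\cdot f]^{-1}$, so
\[
(\gamma_{[f]}a)(\eta)=[\eta^{-1}\cdot f]\cdot a(\eta)=\big(v(f)av(f)^*\big)(\eta).
\]
The other two identities in \eqref{eqn:crossed} are immediate.
\end{proof}

To make $C$ simple we use Toeplitz--Pimsner algebras. Let $(X,\Phi)$ be a faithful, non-degenerate correspondence over a non-zero C$^*$-algebra $C$, and let $\cT_X$ be the C$^*$-algebra generated by $C$ and the creation operators $T_\xi$ on its Fock module. It is nuclear when $C$ is \cite[Theorem 4.6.25]{BO08}. By \cite[Theorem 1.6]{KI24}, it is simple if and only if $\Phi(C)\cap\bK(X)=0$ and no ideal $J\neq0,C$ satisfies $\langle X,\Phi(J)X\rangle\subset J$.

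\begin{proposition}\label{prop:simple}
There is a simple, separable, nuclear C$^*$-algebra with a $(\Gamma,\widetilde K)$-action.
\end{proposition}
\begin{proof}
Let $\pi$ be a faithful, non-degenerate representation of $C$ of infinite multiplicity on a separable Hilbert space $\cH$, extended to multipliers. Let $Y=\cH\otimes D$, a Hilbert $D$-module on which $C$ acts on the left through $\pi$. Put
\[
[f]\cdot y=\pi(v(f))\,y\,f^*.
\]
As $v(z)=z1$ for $z\in\bT$, this is a well defined, strongly continuous, isometric action of $K$ on $Y$. For $k\in K$, $y,y'\in Y$, $d\in D$ and $a\in C$ it satisfies
\begin{gather*}
\langle k\cdot y,k\cdot y'\rangle=k\cdot\langle y,y'\rangle,\qquad k\cdot(yd)=(k\cdot y)(k\cdot d),\\
k\cdot(\pi(a)y)=\pi(\gamma_k(a))(k\cdot y).
\end{gather*}
By the first two identities, $X=\Ind(Y)$ is a Hilbert $C$-module under pointwise operations. By the third,
\[
(\Phi(a)\xi)(\eta)=\pi(\gamma_\eta^{-1}(a))\,\xi(\eta)
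\]
defines a left action of $C$ on $X$. It is faithful by Lemma \ref{lem:ind}. If $(e_j)$ is an increasing approximate unit of $C$, then the functions $\eta K\mapsto\|\langle\xi,\xi-\Phi(e_j)\xi\rangle(\eta)\|$ in $C_0(G)$ decrease pointwise to zero. By Dini's theorem they converge uniformly, so $\Phi$ is non-degenerate.

Suppose that $\Phi(a)\in\bK(X)$. Evaluating at the identity of $\Gamma$, we find that $\pi(a)\otimes1$ lies in $\bK(Y)=\bK(\cH)\otimes D$. So $\pi(a)$ is compact, and $a=0$. Next let $J$ be a non-zero ideal of $C$. For each $\eta$, the algebra $\pi(\gamma_\eta^{-1}(J))$ is non-zero. By Lemma \ref{lem:ind}, some element of $\langle X,\Phi(J)X\rangle$ therefore does not vanish at $\eta$. By Lemma \ref{lem:C}, the set $\langle X,\Phi(J)X\rangle$ lies in no proper ideal. Hence $\cT_X$ is simple, separable and nuclear.

Let $\Lambda_\eta$ denote left translation on $X$. Directly from the definitions,
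\[
\langle\Lambda_\eta\xi,\Lambda_\eta\xi'\rangle=\gamma_\eta(\langle\xi,\xi'\rangle),\qquad\Lambda_\eta(\Phi(a)\xi a')=\Phi(\gamma_\eta(a))(\Lambda_\eta\xi)\gamma_\eta(a').
\]
So $\gamma$ extends to an action on $\cT_X$ with $\gamma_\eta(T_\xi)=T_{\Lambda_\eta\xi}$, which is continuous by Lemma \ref{lem:ind}. The inclusion $C\subset\cT_X$ is non-degenerate, so $v$ is a strictly continuous homomorphism into the multipliers of $\cT_X$. It remains to check the middle identity of \eqref{eqn:crossed} on the generators $T_\xi$. We have
\[
(\Lambda_{[f]}\xi)(\eta)=[\eta^{-1}\cdot f]\cdot\xi(\eta)=\pi\big(\gamma_\eta^{-1}(v(f))\big)\,\xi(\eta)\,(\eta^{-1}\cdot f)^*=\big(\Phi(v(f))\,\xi\,v(f)^*\big)(\eta).
\]
Thus $\gamma_{[f]}(T_\xi)=v(f)T_\xi v(f)^*$, as required.
\end{proof}

\begin{theorem}\label{thm:O2}
Let $G$ be a second countable, locally compact group. Every class $[\omega]\in H^3_b(G,\bT)$ is the lifting obstruction of a $G$-kernel on $\cO_2$.
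\end{theorem}
\begin{proof}
Tensor the algebra of Proposition \ref{prop:simple} with $\cO_2\otimes\bK$, on which $\Gamma$ acts trivially. By the theorems of Kirchberg and Phillips (see \cite[Chapters 7 and 8]{RO02}), the result is isomorphic to $\cO_2\otimes\bK$. So $\cO_2\otimes\bK$ has a $(\Gamma,\widetilde K)$-action $(\gamma,v)$. Put
\[
\alpha_g=\gamma_{\hat g},\qquad u(g,h)=v(f_{g,h}).
\]
These maps are Borel. Identity \eqref{eqn:anom1} follows from \eqref{eqn:section} and \eqref{eqn:crossed}, and identity \eqref{eqn:anom2} follows from \eqref{eqn:f} and \eqref{eqn:crossed}.

Any two non-zero projections in $\cO_2\otimes\bK$ are Murray--von Neumann equivalent \cite{CU81}, and hence unitarily equivalent, as the algebra is stable. So Lemma \ref{lem:reduce}(i) applies to $p=1\otimes e_{11}$ and gives an $\omega$-anomalous action on $\cO_2$. Lemma \ref{lem:reduce}(ii) then gives a $G$-kernel with obstruction $[\omega]$ on $\cO_2\otimes\cO_\infty\cong\cO_2$.
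\end{proof}

\begin{remark}
One cannot replace $\cO_2$ by $\cZ$ or $\cO_\infty$ in Theorem \ref{thm:O2}. On these algebras every kernel of a finite group has trivial obstruction \cite{EGP23,IZ23}.
\end{remark}

\section{A $2$-cocycle that does not arise on any exact C$^*$-algebra}
Let $G$ be discrete and $\omega\in Z^2(G,\bT)$. A projective representation of $G$ on a unital algebra has lifting obstruction $[\omega]$ exactly when it has a lift by unitaries with $u_gu_{g'}=\omega(g,g')u_{gg'}$. As in \cite{GP25}, we call this a $(G,[\omega])$-representation.

\begin{theorem}\label{thm:degreetwo}
There are a finitely generated, residually finite group $G$ and a class $[\omega]\in H^2(G,\bT)$ of order two such that there is no $(G,[\omega])$-representation on $\cR$, or on any non-zero unital exact C$^*$-algebra.
\end{theorem}
\begin{proof}
By \cite{OS18} there is a finitely generated, residually finite group $H$ such that $C_r^*(H)$ is not exact. In particular $H$ is not amenable. Let $V=\bigoplus_H(\bZ_2\times\bZ_2)$ and $G=V\rtimes H$. This wreath product is finitely generated, and it is residually finite by \cite{GR57}. Write the elements of $V$ as pairs $(a,b)$ with $a,b\in\bigoplus_H\bZ_2$. The bicharacter
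\[
c\big((a,b),(a',b')\big)=(-1)^{\sum_{k\in H}b_ka'_k}
\]
is $H$-invariant, so $\omega((x,h),(x',h'))=c(x,h\cdot x')$ is a $2$-cocycle on $G$ with values $\pm1$.

Let $u$ be a lift of a $(G,[\omega])$-representation on $B$, with cocycle $\omega$. The self-adjoint unitaries $X_k=u_{(\delta_k,0)}$ and $Z_k=u_{(0,\delta_k)}$ anticommute, and those belonging to different $k\in H$ commute. So they generate a unital copy of $\bigotimes_HM_2$. In particular $B\neq\mathbb{C}$, which shows that $[\omega]$ has order two. Moreover $h\mapsto u_h$ is a unitary representation of $H$ with $u_hZ_ku_h^*=Z_{hk}$.

There is a product state on $\bigotimes_HM_2$ which sends $Z_e$ to $-1$, and $Z_k$ to $1$ for $k\neq e$. Extend it to a state $\psi$ on $B$. Each $Z_k$ lies in the multiplicative domain of $\psi$. So for $h\neq e$,
\[
\psi(u_h)=-\psi(u_hZ_e)=-\psi(Z_hu_h)=-\psi(u_h),
\]
and $\psi(u_h)=0$. Thus the GNS representation of the restriction of $\psi$ maps $C^*(u_h:h\in H)$ onto $C_r^*(H)$. Exactness passes to subalgebras and to quotients (see \cite[Corollary 9.4.3]{BO08}), so $B$ is not exact.

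Now suppose that $B=\cR$, with trace $\tau$. Given $h\neq e$ and $m\in\bN$, choose $k_1,\dots,k_m\in H$ so that the $2m$ elements $k_i$ and $hk_i$ are distinct. The unitaries $Z_{k_i}Z_{hk_i}$ are orthonormal in $L^2(\cR)$, and
\[
\tau(u_h)=\tau(Z_{k_i}u_hZ_{k_i})=\tau(Z_{k_i}Z_{hk_i}u_h).
\]
Bessel's inequality gives $m|\tau(u_h)|^2\leq1$ for every $m$, so $\tau(u_h)=0$. The unitaries $u_h$ therefore generate a copy of $L(H)$ inside $\cR$. This is impossible, as $H$ is not amenable.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BK26} M. Bischoff and P. Karmakar, \emph{Anomalies for compact simple Lie groups via $G$-kernels for loop group nets}, arXiv:2610.23321.
\bibitem{BL58} R. J. Blattner, \emph{Automorphic group representations}, Pacific J. Math. 8 (1958), 665--677.
\bibitem{BO08} N. P. Brown and N. Ozawa, \emph{C$^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.
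\bibitem{CO76} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976), 73--115.
\bibitem{CO77} A. Connes, \emph{Periodic automorphisms of the hyperfinite factor of type II$_1$}, Acta Sci. Math. (Szeged) 39 (1977), 39--66.
\bibitem{CFW81} A. Connes, J. Feldman and B. Weiss, \emph{An amenable equivalence relation is generated by a single transformation}, Ergodic Theory Dynam. Systems 1 (1981), 431--450.
\bibitem{CU81} J. Cuntz, \emph{K-theory for certain C$^*$-algebras}, Ann. of Math. 113 (1981), 181--197.
\bibitem{EM47} S. Eilenberg and S. MacLane, \emph{Cohomology theory in abstract groups. II}, Ann. of Math. 48 (1947), 326--341.
\bibitem{EGP23} S. Evington and S. Gir\'on Pacheco, \emph{Anomalous symmetries of simple operator algebras}, Adv. Math. 420 (2023).
\bibitem{FD88} J. M. G. Fell and R. S. Doran, \emph{Representations of $^*$-algebras, locally compact groups, and Banach $^*$-algebraic bundles}, Vol.~1, Academic Press, 1988.
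\bibitem{GP25} S. Gir\'on Pacheco, \emph{Projective representations on operator algebras}, arXiv preprint, 2025.
\bibitem{GR57} K. W. Gruenberg, \emph{Residual properties of infinite soluble groups}, Proc. London Math. Soc. 7 (1957), 29--62.
\bibitem{IZ23} M. Izumi, \emph{$G$-kernels of Kirchberg algebras}, arXiv:2309.03441.
\bibitem{JO79} V. F. R. Jones, \emph{An invariant for group actions}, Lecture Notes in Math. 725, Springer, 1979, 237--253.
\bibitem{JO80} V. F. R. Jones, \emph{Actions of finite groups on the hyperfinite type II$_1$ factor}, Mem. Amer. Math. Soc. 237 (1980).
\bibitem{KE95} A. S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.
\bibitem{KI24} K. Kitamura, \emph{Actions of tensor categories on Kirchberg algebras}, arXiv:2405.18429.
\bibitem{KU04} A. Kumjian, \emph{On certain Cuntz--Pimsner algebras}, Pacific J. Math. 217 (2004), 275--289.
\bibitem{LP18} G. Last and M. Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, 2018.
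\bibitem{MO76} C. C. Moore, \emph{Group extensions and cohomology for locally compact groups. III}, Trans. Amer. Math. Soc. 221 (1976), 1--33.
\bibitem{NI26} T. Nishihara, \emph{Compact group Rohlin actions and $G$-kernels on von Neumann algebras}, arXiv:2601.22941.
\bibitem{OC85} A. Ocneanu, \emph{Actions of discrete amenable groups on von Neumann algebras}, Lecture Notes in Math. 1138, Springer, 1985.
\bibitem{OS18} D. Osajda, \emph{Residually finite non-exact groups}, Geom. Funct. Anal. 28 (2018), 509--517.
\bibitem{RO02} M. R\o rdam, \emph{Classification of nuclear, simple C$^*$-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.
\bibitem{SU80} C. E. Sutherland, \emph{Cohomology and extensions of von Neumann algebras. II}, Publ. Res. Inst. Math. Sci. 16 (1980), 135--174.
\bibitem{SU85} C. E. Sutherland, \emph{A Borel parametrization of Polish groups}, Publ. Res. Inst. Math. Sci. 21 (1985), 1067--1086.
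\bibitem{WI73} D. Wigner, \emph{Algebraic cohomology of topological groups}, Trans. Amer. Math. Soc. 178 (1973), 83--93.
\end{thebibliography}
\end{document}
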